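\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\eps{\varepsilon}

\title[Small deviations in random scenery]
{Small deviations for stable processes in random scenery and applications to Chung's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact logarithmic small ball asymptotics, in the uniform norm, of every symmetric Kesten--Spitzer process. For Brownian motion in Brownian scenery the exponent is $4/5$ and the constant is $5(\pi^2/24)^{3/5}$. We deduce Chung's law of the iterated logarithm for these processes and for simple random walk in random scenery.
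\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper solves the small ball problem for the symmetric self-similar processes that arise as limits of one-dimensional random walks in random scenery \cite{Bo,KS}. Their upper tails and the usual law of the iterated logarithm have been understood, for Gaussian scenery, since \cite{KL,CKS}. To our knowledge, the order of the small deviations and the norming in Chung's law were not known in any case, including the Brownian one. See \cite{LS} for background on such questions.

Fix $\alpha\in(1,2]$ and $\beta\in(0,2]$. Let $X$ be a L\'evy process with $\E e^{ikX_t}=e^{-t|k|^\alpha}$, and let $L_t(x)$ be its jointly continuous local time. Let $W$ be an independent two-sided L\'evy process with $\E\exp(i\int g\,dW)=\exp(-\int|g|^\beta dx)$. The Kesten--Spitzer process is
\[
Z_t:=\int_\R L_t(x)\,dW(x).
\]
It is continuous, has stationary increments, and is self-similar of index $H=1-\frac1\alpha+\frac1{\alpha\beta}$. We write $Z^*_t:=\sup_{s\le t}|Z_s|$. The process built in the same way from two \emph{standard} Brownian motions is denoted by $\Delta$.

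\subsection{Statement of main results}

Set
\[
\gamma:=\Big(\frac\alpha2+\frac1\beta-\frac1\alpha+\frac1{\alpha\beta}\Big)^{-1},
\qquad p:=\Big(\frac2\beta+\alpha-1\Big)^{-1}\in(0,1).
\]
Let $\cE(f):=\frac1{2\pi}\int|k|^\alpha|\hat f(k)|^2dk$ be the Dirichlet form of $X$, where $\hat f(k)=\int e^{-ikx}f(x)\,dx$. Let $\Phi$ be the centered stationary Gaussian process with covariance $\frac1{2\pi}\int e^{ikx}(1+|k|^\alpha)^{-1}dk$.

\begin{theorem}\label{t.main}
For all $\alpha\in(1,2]$ and $\beta\in(0,2]$, the limit
\begin{equation}\label{e.chi}
\chi:=-\lim_{\lambda\to\infty}\lambda^{-p}\log\E\exp\Big(-(2\lambda)^{\beta/2}\int_0^1|\Phi(x)|^\beta dx\Big)
\end{equation}
exists in $(0,\infty)$, and
\[
\lim_{\eps\downarrow0}\eps^\gamma\log\P(Z_1^*\le\eps)=-\kappa\in(-\infty,0),
\]
where, with $b:=\chi(\pi^2/4)^p$,
\begin{equation}\label{e.kappa}
\kappa:=\inf\Big\{\cE(f)+b\int_\R|f|^{2p}dx:\ \|f\|_2=1\Big\}.
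\end{equation}
\end{theorem}

In every case $\gamma$ is strictly less than $1/H$, the exponent suggested by fractional Brownian motion. For Gaussian scenery the constants can be evaluated.

\begin{theorem}\label{t.gauss}
If $\beta=2$, then $\gamma=2\alpha/(\alpha^2+\alpha-1)$, $p=1/\alpha$, and $b=\pi^{2/\alpha}/(2\sin(\pi/\alpha))$. For Brownian motion in Brownian scenery,
\[
\lim_{\eps\downarrow0}\eps^{4/5}\log\P\Big(\sup_{0\le t\le1}|\Delta_t|\le\eps\Big)
=-5\Big(\frac{\pi^2}{24}\Big)^{3/5}.
\]
\end{theorem}

These estimates give the following laws of Chung type.

\begin{theorem}\label{t.LIL}
For all $\alpha\in(1,2]$ and $\beta\in(0,2]$,
\[
\liminf_{t\to\infty}\frac{(\log\log t)^{1/\gamma}}{t^H}\,Z_t^*=\kappa^{1/\gamma}\qquad\text{a.s.}
\]
Further, let $S$ be simple symmetric random walk on $\mathbb Z$. Let $\{\zeta_x\}_{x\in\mathbb Z}$ be i.i.d., independent of $S$, with mean $0$, variance $1$, and a finite moment of some order greater than $2$. Then $K_m:=\sum_{i\le m}\zeta_{S_i}$ satisfies
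\[
\liminf_{n\to\infty}\frac{(\log\log n)^{5/4}}{n^{3/4}}\max_{m\le n}|K_m|
=5^{5/4}\Big(\frac{\pi^2}{24}\Big)^{3/4}\qquad\text{a.s.}
\]
\end{theorem}

\subsection{Discussion}

Khoshnevisan and Lewis \cite{KL} proved the limsup law for $\beta=2$, and Cs\'aki, K\"onig and Shi \cite{CKS} identified its constant for $\Delta$. Upper deviations of the discrete model are treated in \cite{GKS}, and the one-sided exit problem in \cite{CGPS1}.

The closest earlier estimate that we know is due to P\`ene \cite{Pe}. She showed that the $m$th moment of the local time of $\Delta$ at zero, constructed in \cite{CGPS2}, lies between $(cm)^{3m/4}$ and $m^{(5/4+o(1))m}$. The finite-dimensional densities of $\Delta$ are largest at the origin. Hence the $m$th moment of the time spent in $[-\eps,\eps]$ is at most $(2\eps)^m$ times the moment she estimates, and her result implies the upper bound $\exp(-\eps^{-4/5+o(1)})$ for the small ball probability. Theorem \ref{t.gauss} removes the $o(1)$, supplies the lower bound, and finds the constant. By the same inequality, it shows that $5/4$ is the true exponent for these moments.

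Our method comes from Dobbs and Melcher \cite{DM}, who build on Kuelbs and Li \cite{KuL}. They write a stochastic integral as a Brownian motion on an independent clock. Conditioning then reduces its small deviations to the Laplace transform of the clock. We have no exact representation of this kind for $Z$, but we show that one holds asymptotically for the atypical sceneries that keep $Z$ small.

Here is the heuristic for $\Delta$, with $X$ and $W$ standard. By It\^o's formula, $\Delta_t$ equals $-2\int_0^tW(X_s)\,dX_s$ plus a boundary term. When $W$ is small and oscillates rapidly, this integral behaves as an independent Brownian motion run with the clock $4\int L_tW^2dx$. Taking the Laplace transform in $W$ leaves $\E\exp(-\frac\pi{2\eps}\int\sqrt{L_1}\,dx)$, whose decay is governed by Nash's inequality.

The proof uses several other known ideas. The martingale decomposition is that of Fukushima \cite{FOT} and Kipnis and Varadhan \cite{KV}. Theorem \ref{t.rep} is a variant of the asymptotic Knight theorem \cite[Chapter XIII]{RY}. Projection to a circle comes from the work of Donsker and Varadhan on the Wiener sausage \cite{DV2}. The use of a correlation inequality to discard smoother terms follows Li \cite{Li}.

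Section \ref{s.fixed} treats deterministic sceneries: we prove the representation and turn it into upper and lower bounds over long times. In Section \ref{s.random} we find the Laplace asymptotics of the clock, average over the scenery, and prove the three theorems.

\section{Small deviation estimates in a fixed scenery}\label{s.fixed}

Throughout, $\theta:=\pi^2/8$, and $c$ is a positive constant that may change from line to line. We write $P_x,E_x$ when $X$ starts at $x$ and the scenery is fixed. The letters $B,B'$ denote standard Brownian motions independent of everything else. Anderson's inequality and the eigenfunction expansion on $(-1,1)$ give the classical bounds
\begin{align}
\P\Big(\sup_{s\le t}|y+B_s|\le1\Big)&\le\tfrac4\pi e^{-\theta t}
&&(y\in\R,\ t\ge0),\label{e.bmu}\\
\P\Big(\sup_{s\le t}|y+B_s|<1,\ |y+B_t|<\tfrac12\Big)&\ge c(t_0)e^{-\theta t}
&&(|y|\le\tfrac12,\ t\ge t_0>0).\label{e.bml}
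\end{align}
The transition density $\mathsf p_t$ of $X$ is bounded by $ct^{-1/\alpha}$. Under any $P_x$, $L_t(y)$ is stochastically dominated by $L_t(0)$ under $P_0$, which has all exponential moments.

\begin{notation}
Let $\cL$ be the generator of $X$ and $G:=(1-\cL)^{-1}$. Let $\cH$ be the Hilbert space of real tempered distributions with
\[
\|v\|^2:=\frac1{2\pi}\int\frac{|\hat v(k)|^2}{1+|k|^\alpha}\,dk=\cE(Gv)+\|Gv\|_2^2<\infty.
\]
We also use the weaker norm $\|v\|_*:=\|Gv\|_2$. Put $\Gamma(u):=2(u')^2$ if $\alpha=2$. Otherwise put $\Gamma(u):=\int(u(\cdot+z)-u)^2\nu(dz)$, where $\nu$ is the L\'evy measure of $X$. The associated bilinear form is $\Gamma(u,w)$. For $v\in\cH$ and a finite measure $\mu$, set
\[
\mu_v(dx):=\Gamma(Gv)(x)\,dx,\qquad C_t^\mu:=\int L_t(x)\,\mu(dx).
\]
\end{notation}

Since $\int\Gamma(u)\,dx=2\cE(u)$, we have
\begin{equation}\label{e.mass}
\mu_v(\R)=2\|v\|^2-2\|v\|_*^2.
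\end{equation}
Splitting the Fourier integral at $|k|=K\ge1$ and using Cauchy--Schwarz gives
\begin{equation}\label{e.sup}
\|Gv\|_\infty\le c\big(K^{1/2}\|v\|_*+K^{(1-\alpha)/2}\|v\|\big).
\end{equation}

\begin{prop}\label{p.A}
The map $v\mapsto A^v_t:=\int_0^tv(X_s)\,ds$ extends linearly from $C_c^\infty$ to $\cH$. Each $A^v$ is a continuous additive functional, and
\begin{equation}\label{e.L2}
\sup_xE_x\sup_{s\le t}|A_s^v|^2\le c(t)\|v\|^2.
\end{equation}
With $u=Gv$,
\begin{equation}\label{e.dec}
A_t^v=M_t^v+u(X_0)-u(X_t)+\int_0^tu(X_s)\,ds,
\end{equation}
where $M^v$ is an $L^2$-martingale with $\langle M^v\rangle=C^{\mu_v}$ and jumps bounded by $2\|u\|_\infty$.
\end{prop}

\begin{proof}
For $v\in C_c^\infty$, \eqref{e.dec} and the bracket come from It\^o's formula and $\cL u=u-v$. Also $E_xC_t^{\mu_v}\le2\|v\|^2E_0L_t(0)$. Doob's inequality and \eqref{e.sup} give \eqref{e.L2}. Everything extends by density, since $v\mapsto\Gamma(Gv)$ is continuous from $\cH$ to $L^1$.
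\end{proof}

By mollification, if $v$ vanishes on an open interval, then $A^v$ vanishes as long as $X$ stays in a compact subinterval. Thus $A^v$ is also defined for sums of elements of $\cH$ whose supports form a locally finite family. The measure $\mu_v$ is nearly local as well.

\begin{lemma}\label{l.loc}
Let $\rho>0$, and let $v,w\in\cH$ be supported in compact intervals $J,J'$. Then
\[
\mu_v\{x:\operatorname{dist}(x,J)\ge\rho\}\le c(\rho)\|v\|_*^2.
\]
If $\operatorname{dist}(J,J')\ge2\rho$, then $\int|\Gamma(Gv,Gw)|\,dx\le c(\rho)(\|v\|_*\|w\|+\|v\|\|w\|_*)$.
\end{lemma}

\begin{proof}
Choose a smooth $\phi$ with values in $[0,1]$, equal to $0$ near $J$ and to $1$ at distance at least $\rho$ from $J$, with $\|\cL\phi\|_\infty\le c(\rho)$. For smooth $v$ and $u=Gv$,
\[
\Gamma(u)=\cL(u^2)-2u\cL u=\cL(u^2)+2uv-2u^2.
\]
If $\phi v=0$, this gives $\int\phi\,d\mu_v\le\int u^2\cL\phi\,dx\le c(\rho)\|v\|_*^2$. Mollification proves the first claim. For the second, use $|\Gamma(Gv,Gw)|\le\Gamma(Gv)^{1/2}\Gamma(Gw)^{1/2}$ and Cauchy--Schwarz, noting that each point is at distance at least $\rho$ from $J$ or from $J'$.
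\end{proof}

\subsection{An asymptotic representation theorem}

\begin{theorem}\label{t.rep}
Suppose that $\sup_n\|v_n\|<\infty$, $\|v_n\|_*\to0$, $\mu_{v_n}\to\mu$ vaguely, and $x_n\to x$. On each time interval $[0,\tau]$, the law of $(X,A^{v_n})$ under $P_{x_n}$ converges weakly to the law of $(X,B(C^\mu))$ under $P_x$. The first coordinate carries the Skorokhod topology and the second the uniform topology.
\end{theorem}

\begin{proof}
After translating, we may assume $x_n=x=0$. Write $u_n=Gv_n$, $M^n=M^{v_n}$ and $C=C^\mu$. By \eqref{e.sup}, $\|u_n\|_\infty\to0$. By \eqref{e.dec} it is therefore enough to treat $M^n$.

Since $L_t\in C_c(\R)$, we have $\langle M^n\rangle_t\to C_t$ a.s. The convergence is uniform on $[0,\tau]$, because the brackets are increasing and $C$ is continuous. Hence $\{M^n\}$ is tight \cite[Theorem VI.4.13]{JS}. Its limit points are continuous because the jumps tend uniformly to zero.

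By \eqref{e.mass} and Jensen's inequality, every exponential moment of $C_\tau$ is finite, and those of $\langle M^n\rangle_\tau$ are bounded in $n$. By Burkholder's inequality, every moment of $\sup_{t\le\tau}|M_t^n|$ is bounded in $n$. So martingale identities pass to any limit point $(X,C,M)$ of $(X,C,M^n)$. In the filtration of the limit, $X$ is a L\'evy process, $M$ is a continuous martingale, and $\langle M\rangle=C$.

We claim that $[M,X]=0$. If $\alpha<2$, this holds because $X$ has no continuous martingale part. If $\alpha=2$, then $u_n'\to0$ weakly in $L^2$, so $\langle M^n,X\rangle_t=2\int L_tu_n'\,dx\to0$ a.s. These variables are uniformly integrable by the Kunita--Watanabe inequality. Thus $MX$ is a martingale, which proves the claim.

For deterministic step functions $g,k$, consider the local martingales
\begin{align*}
U_t&=\exp\Big(i\int_0^tg\,dM+\frac12\int_0^tg^2dC\Big),\\
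U'_t&=\exp\Big(i\int_0^tk\,dX+\int_0^t|k|^\alpha ds\Big).
\end{align*}
Their covariation is zero, and their product is dominated by $ce^{cC_\tau}$. Hence $\E U_\tau U'_\tau=1=\E U'_\tau$. As $k$ is arbitrary, $\E[U_\tau\mid X]=1$. Since $C$ is a function of $X$, this says that
\[
\E\big[e^{i\int_0^\tau g\,dM}\mid X\big]=e^{-\frac12\int_0^\tau g^2dC}.
\]
So, given $X$, the process $M$ has the law of $B(C)$.
\end{proof}

\subsection{Upper and lower bounds}

We begin with the upper bound, for sceneries made of short separated blocks.

\begin{notation}\label{n.V}
Fix $\eta\in(0,1)$ and $D>0$. For $\delta\in(0,1)$ and $j\in\mathbb Z$, let
\[
I_j=[j\delta,(j+1)\delta),\qquad J_j=[j\delta,(j+1-\eta)\delta].
\]
Let $\cV(\delta,\eps)$ be the set of sums $v=\sum_jv_j$ with $v_j\in\cH$ supported in $J_j$, $\|v_j\|^2\le D\delta$, and $\|v_j\|_*\le\eps$. For such $v$ put
\[
q_v:=\frac2\delta\sum_j\|v_j\|^21_{I_j}\le2D.
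\]
\end{notation}

\begin{lemma}\label{l.step}
Let $\tau,\sigma>0$. For every sufficiently small $\delta$ there is $\eps>0$ such that, for all $v\in\cV(\delta,\eps)$, $x,y\in\R$, and Borel $g:\R\to[0,1]$,
\[
E_x\Big[g(X_{\tau+1});\ \sup_{t\le\tau}|y+A_t^v|\le1\Big]
\le\frac4\pi E_x\Big[g(X_{\tau+1})e^{-\theta\int_0^\tau q_v(X_t)dt}\Big]+\sigma.
\]
\end{lemma}

\begin{proof}
We may assume $|y|\le1$ and, by translation, $x\in[0,\delta)$. Choose $R$ with $P_0(\sup_{t\le\tau}|X_t|>R-3)<\sigma/6$. Delete the blocks for which $I_j\not\subset[-R,R]$. This changes each expectation by at most $\sigma/6$, so it suffices to prove the inequality with $\sigma/2$ for such truncated $v$.

Suppose that, along a sequence $\delta_n\to0$, this fails for every $\eps>0$. Take counterexamples $v^n,x_n,y_n,g_n$ with $\eps=\eps_n$. There are at most $2R/\delta_n$ blocks, separated by gaps $\eta\delta_n$. By Lemma \ref{l.loc} and \eqref{e.mass}, we can choose $\eps_n$ so small that $\|v^n\|_*\to0$ and
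\[
\Big|\int\phi\,d\mu_{v^n}-\int\phi\,q_{v^n}dx\Big|
\le\frac{\|\phi\|_\infty}n+cRD\delta_n\operatorname{Lip}(\phi)
\]
for all bounded Lipschitz $\phi$. Indeed, as $\eps\to0$ with $\delta_n$ fixed, the cross terms between blocks vanish in $L^1$, as does the mass of each $\mu_{v_j}$ beyond distance $\delta_n$ from $J_j$.

Taking $\phi=1$ shows that $\|v^n\|$ is bounded. Along a subsequence, $\mu_{v^n}$ and $q_{v^n}dx$ have a common vague limit $\mu$, and $y_n\to y$. We may also assume that the equicontinuous functions $\mathsf p_1*g_n$ converge locally uniformly to some $h$. By the Markov property, Theorem \ref{t.rep} and the portmanteau theorem, the upper limit of the left side is at most
\[
E_0\Big[h(X_\tau);\ \sup_{t\le\tau}|y+B(C_t^\mu)|\le1\Big]
\le\frac4\pi E_0\big[h(X_\tau)e^{-\theta C_\tau^\mu}\big].
\]
Here we conditioned on $X$ and used \eqref{e.bmu}. By the occupation formula, the last expression is the limit of the first term on the right side. This is a contradiction.
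\end{proof}

\begin{prop}\label{p.up}
For every sufficiently small $\delta$ there are $\eps,c>0$ such that, for all $v\in\cV(\delta,\eps)$ and $N>0$,
\[
P_0\Big(\sup_{t\le N}|A_t^v|\le1\Big)\le ce^{\eta N}E_0\exp\Big(-\theta\int_0^Nq_v(X_t)\,dt\Big).
\]
\end{prop}

\begin{proof}
Put $d=2\theta D$ and $K=\frac4\pi e^d$. Choose $s>1$ with $4Ke^d\le e^{\eta s}$, and apply Lemma \ref{l.step} with $\tau=s-1$ and $2\sigma=e^{-ds^2}$. Define the kernels
\begin{align*}
T(x,dz)&=E_x\big[e^{-\theta\int_0^sq_v(X_t)dt};\ X_s\in dz\big],\\
Q_y(x,dz)&=P_x\Big(\sup_{t\le s}|y+A_t^v|\le1,\ X_s\in dz\Big).
\end{align*}
Since $\theta q_v\le d$, every Borel set $F$ satisfies
\[
Q_y(x,F)\le e^{ds}T(x,F),\qquad Q_y(x,F)\le KT(x,F)+\sigma.
\]
Let $F_{x,y}$ be the set where a jointly measurable density of $Q_y(x,\cdot)$ with respect to $T(x,\cdot)$ exceeds $2K$. The second inequality gives $Q_y(x,F_{x,y})\le2\sigma$.

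Let $n=\lfloor N/s\rfloor$. Call step $i\le n$ \emph{bad} if $X_{is}\in F_{x,y}$, where $(x,y)=(X_{(i-1)s},A^v_{(i-1)s})$. For $S\subset\{1,\dots,n\}$, let $w_S$ be the probability that $\sup_{t\le ns}|A_t^v|\le1$ and that $S$ is the set of bad steps. Applying the Markov property from the last step to the first gives both
\[
w_S\le(2\sigma)^{|S|}\qquad\text{and}\qquad w_S\le(2K)^ne^{ds|S|}\,T^n1(0).
\]
If $|S|>n/s$, the first bound is at most $e^{-dsn}\le T^n1(0)$. If $|S|\le n/s$, the second is at most $(2Ke^d)^nT^n1(0)$. Therefore
\[
\sum_Sw_S\le(4Ke^d)^nT^n1(0)\le e^{\eta N}e^{ds}E_0e^{-\theta\int_0^Nq_v(X_t)dt}.\qedhere
\]
\end{proof}

For the lower bound, fix $R>0$ and a non-negative $f\in C_c^\infty((-R,R))$ with $\|f\|_2=1$. Put
\[
\Lambda(\mu):=\cE(f)+\theta\int f^2d\mu,
\]
and let $\varrho$ be the exit time of $X$ from $(-R-1,R+1)$.

\begin{lemma}\label{l.FK}
For each $K>0$ there is $c>0$ such that, whenever $\mu(\R)\le K$, $|x|\le R$ and $\tau\ge1$,
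\[
E_x\big[e^{-\theta C_\tau^\mu};\ \tau<\varrho,\ |X_\tau|<R\big]\ge ce^{-\tau\Lambda(\mu)}.
\]
\end{lemma}

\begin{proof}
The operators $T_tg(x)=E_x[e^{-\theta C_t^\mu}g(X_t);\,t<\varrho]$ form the symmetric semigroup of the form $\cE(g)+\theta\int g^2d\mu$, with $g$ vanishing outside $(-R-1,R+1)$; see \cite[Sections 4.4 and 6.1]{FOT}. The spectral theorem and Jensen's inequality give $\langle f,T_tf\rangle\ge e^{-t\Lambda(\mu)}$.

Let $g\ge0$ be supported in $[-R,R]$. The density of the killed process is continuous and positive inside the interval, so $E_x[g(X_1);\,1<\varrho]\ge c\int g$. On the other hand, since $\alpha>1$,
\[
E_x[C_1^\mu g(X_1)]=\int\mu(dz)\int_0^1\mathsf p_t(z-x)\,(\mathsf p_{1-t}*g)(z)\,dt\le cK\int g.
\]
Jensen's inequality, under the probability proportional to $g(X_1)1_{\{1<\varrho\}}dP_x$, now gives $T_1g(x)\ge c\int g$. Consequently
\[
T_\tau f(x)\ge c\int_{-R}^RT_{\tau-1}f\ge\frac{c}{\|f\|_\infty}\langle f,T_{\tau-1}f\rangle\ge ce^{-\tau\Lambda(\mu)}.
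\]
Finally, $f\le\|f\|_\infty1_{(-R,R)}$.
\end{proof}

In the next statement, a small independent Brownian motion keeps the clock from degenerating. Anderson's inequality will remove it later.

\begin{prop}\label{p.low}
For $K,\eta>0$ there are $\eps,c>0$ such that, whenever $\|v\|\le K$, $\|v\|_*\le\eps$ and $N>0$,
\[
P_0\Big(\sup_{t\le N}|X_t|<R+2,\ \sup_{t\le N}|A_t^v+\eta B'_t|\le1\Big)
\ge ce^{-N(\Lambda(\mu_v)+\theta\eta^2+\eta)}.
\]
\end{prop}

\begin{proof}
For $\tau\ge1$, let $O$ be the open set of pairs of paths $(X,Y)$ with
\[
\sup_{t\le\tau}|X_t|<R+2,\quad|X_\tau|<R,\quad\sup_{t\le\tau}|Y_t|<1,\quad|Y_\tau|<\tfrac12.
\]
Given $X$, the process $B(C^\mu)+\eta B'$ is a Brownian motion with clock $C_t^\mu+\eta^2t$. By \eqref{e.bml} and Lemma \ref{l.FK},
\[
P_x\big((X,y+B(C^\mu)+\eta B')\in O\big)\ge2c_1e^{-\tau(\Lambda(\mu)+\theta\eta^2)}
\]
for $|x|\le R$, $|y|\le\frac12$ and $\mu(\R)\le2K^2$. The constant $c_1$ does not depend on $\tau$, so we may fix $\tau$ with $c_1\ge e^{-\eta\tau}$.

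There is then $\eps>0$ such that, for these $x,y$ and all $v$ as in the statement,
\begin{equation}\label{e.one}
P_x\big((X,y+A^v+\eta B')\in O\big)\ge c_1e^{-\tau(\Lambda(\mu_v)+\theta\eta^2)}.
\end{equation}
Otherwise, take counterexamples with $\|v_n\|_*\to0$, and pass to a subsequence along which $x_n$ and $y_n$ converge and $\mu_{v_n}$ converges vaguely. Since $\Lambda$ is vaguely continuous and $O$ is open, Theorem \ref{t.rep} contradicts the preceding bound.

Now iterate \eqref{e.one} $\lceil N/\tau\rceil$ times by the Markov property. The rounding only affects $c$, because $\Lambda(\mu_v)$ is bounded.
\end{proof}

\section{Applications to random scenery}\label{s.random}

Call an event \emph{symmetric convex} if it has the form $\{|\int g_n\,dW|\le1\text{ for all }n\}$ for a sequence of deterministic $g_n\in L^\beta$. We rely on two known inequalities.

\begin{theorem}\label{t.cor}
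\textup{(i)} For any real numbers $a_n$,
\[
\P\Big(\Big|a_n+\int g_n\,dW\Big|\le1\text{ for all }n\Big)\le\P\Big(\Big|\int g_n\,dW\Big|\le1\text{ for all }n\Big).
\]
\textup{(ii)} If $F,F'$ are symmetric convex events, then $\P(F\cap F')\ge\P(F)\P(F')$.
\end{theorem}

Part (i) is Anderson's inequality, which applies because symmetric stable vectors are mixtures of centered Gaussian vectors. Part (ii) is Royen's theorem \cite{Ro} for $\beta=2$, and its extension to symmetric stable laws on $\R^n$ by Eskenazis, Nayar and Tkocz \cite{ENT}. Both pass to countably many constraints by monotone limits.

By (i) and independence, deleting the scenery on a Borel set can only increase the probability of a symmetric convex event. By integration over levels, (ii) extends to non-negative variables whose superlevel sets are symmetric convex.

We also need an elementary inequality. Let $v_1,\dots,v_m$ be independent symmetric random elements of $\cH$, and let $Q\ge0$ be a continuous quadratic form. Let $F_j$ be an event determined by $v_j$ and invariant under $v_j\mapsto-v_j$. Inserting independent random signs and applying Jensen's inequality to them gives
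\begin{equation}\label{e.sign}
\E\Big[e^{-Q(\sum_jv_j)};\ \bigcap_jF_j\Big]\ge\prod_j\E\big[e^{-Q(v_j)};\ F_j\big].
\end{equation}

\subsection{Laplace asymptotics for the clock}

For a bounded interval $I$, let $\xi_I$ be the random distribution $\phi\mapsto\int_I\phi\,dW$, defined pathwise by integration by parts.

\begin{lemma}\label{l.dual}
Almost surely $\xi_I\in\cH$, and
\begin{equation}\label{e.dual}
\E e^{-\lambda\|\xi_I\|^2}=\E\exp\Big(-(2\lambda)^{\beta/2}\int_I|\Phi|^\beta dx\Big).
\end{equation}
With $p':=(2/\beta+\alpha)^{-1}<p$, we have, for $\lambda\ge1$,
\begin{equation}\label{e.weak}
-\log\E e^{-\lambda\|\xi_I\|_*^2}\le c(I)\lambda^{p'}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\Phi$ independent of $W$, and let $\Phi_n$ be the smooth process obtained by restricting its spectrum to $[-n,n]$. Compute $\E\exp(i\sqrt{2\lambda}\int_I\Phi_n\,dW)$ in two ways, conditioning on $W$ or on $\Phi$. Letting $n\to\infty$ gives \eqref{e.dual}. Letting $\lambda\downarrow0$ then shows that $\|\xi_I\|<\infty$ a.s.

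The same identity holds for $\|\cdot\|_*$, with a process $\Phi_*$ whose spectral density is $\frac1{2\pi}(1+|k|^\alpha)^{-2}$. Since $1-\cos t\le2|t|^\alpha$, we have $\E|\Phi_*(x)-\Phi_*(y)|^2\le c|x-y|^\alpha$. So the covering numbers of $I$ in the canonical metric are $O(\eps^{-2/\alpha})$. Talagrand's entropy lower bound (see \cite[Section 3]{LS}), with \v{S}id\'ak's inequality to control one value of $\Phi_*$, gives
\[
\P\Big(\sup_I|\Phi_*|\le\eps\Big)\ge\exp(-c\eps^{-2/\alpha}),\qquad0<\eps\le1.
\]
The left side of \eqref{e.weak} is thus at most $c(\lambda^{\beta/2}\eps^\beta+\eps^{-2/\alpha})$. Take $\eps=\lambda^{-\alpha p'/2}$.
\end{proof}

Mollifying $\xi_I$ and using \eqref{e.L2} shows that
\begin{equation}\label{e.ident}
A_t^{\xi_I}=\int_IL_t\,dW\qquad\text{a.s.}
\end{equation}
Each of our norms of $\xi_I$ is a supremum over countably many test functions, so its sublevel sets are symmetric convex. Conditionally on $X$, the event $\{Z_N^*\le r\}$ is symmetric convex too.

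\begin{prop}\label{p.clock}
The limit $\chi$ in \eqref{e.chi} exists in $(0,\infty)$, and for each bounded interval $I$,
\[
\lim_{\lambda\to\infty}\lambda^{-p}\log\E e^{-\lambda\|\xi_I\|^2}=-\chi|I|.
\]
\end{prop}

\begin{proof}
Put $a_\ell(\lambda)=-\log\E\exp(-\lambda\|\xi_{[0,\ell]}\|^2)$. By the scaling of $W$,
\[
\|\xi_{[0,\ell]}\|^2\overset d=\frac{\ell^{1/p}}{2\pi}\int\frac{|\hat\xi_{[0,1]}(k)|^2}{\ell^\alpha+|k|^\alpha}\,dk.
\]
The right side differs from $\ell^{1/p}\|\xi_{[0,1]}\|^2$ by at most $c(\ell)\|\xi_{[0,1]}\|_*^2$. Theorem \ref{t.cor}(ii), used in both directions, and \eqref{e.weak} give
\begin{equation}\label{e.scale}
|a_\ell(\lambda)-a_1(\ell^{1/p}\lambda)|\le c(\ell)\lambda^{p'},\qquad\lambda\ge1.
\end{equation}
So it suffices to treat $I=[0,1]$.

By \eqref{e.sign}, $a_n\le na_1$ for integers $n$. Let $g(t)=a_1(t^{1/p})/t$. Then \eqref{e.scale} gives $g(nt)\le g(t)+ct^{p'/p-1}$ for $n\in\{2,3\}$ and $t\ge1$. Summing a geometric series,
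\[
g(2^i3^jt)\le g(t)+ct^{p'/p-1}\qquad\text{for all }i,j\ge0.
\]
The ratios of consecutive elements of $\{2^i3^j\}$ tend to $1$, because $\log2/\log3$ is irrational. Also $tg(t)$ is non-decreasing. Hence
\[
\limsup_{s\to\infty}g(s)\le g(t)+ct^{p'/p-1}
\]
for every $t\ge1$. It follows that $g$ has a finite limit, which is $\chi$ by \eqref{e.dual}.

It remains to show that $\chi>0$. Let $\phi$ be a rescaled bump supported in $(x-\frac1n,x+\frac1n)$ with $\phi(x)=1$. If all $|y_i-x|\ge1/n$, then Cauchy--Schwarz in Fourier space gives
\[
\operatorname{Var}\Big(\Phi(x)-\sum_ic_i\Phi(y_i)\Big)
=\Big\|\delta_x-\sum_ic_i\delta_{y_i}\Big\|^2
\ge\frac1{\cE(\phi)+\|\phi\|_2^2}\ge cn^{1-\alpha}.
\]
Take $\lambda=n^{1/p}$, and write $\int_0^1|\Phi|^\beta$ as an average of shifted Riemann sums. Jensen's inequality and stationarity give the first inequality in
\[
e^{-a_1(\lambda)}\le\E\exp\Big(-\frac{(2\lambda)^{\beta/2}}n\sum_{j=1}^n|\Phi(j/n)|^\beta\Big)
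\le\big(\E e^{-c|B_1|^\beta}\big)^n.
\]
The second follows from successive conditioning, Anderson's inequality, the variance bound, and $\lambda^{\beta/2}=n^{1+\beta(\alpha-1)/2}$. Thus $g(n)\ge c$.
\end{proof}

We now choose the scale at which the scenery and the motion have comparable costs. Set
\[
r_N:=N^{(1-1/p)/2},\qquad V_I:=\xi_I/r_N,\qquad\Pi_N:=\P(Z_N^*\le r_N).
\]
Since $r_NN^{-H}=N^{-1/\gamma}$, we have
\begin{equation}\label{e.Pi}
\Pi_N=\P(Z_1^*\le N^{-1/\gamma}).
\end{equation}
Recall that $b=\chi(2\theta)^p$. Proposition \ref{p.clock} gives
\begin{equation}\label{e.lap}
\lim_{N\to\infty}\frac1N\log\E e^{-2\theta N\ell\|V_I\|^2}=-b|I|\ell^p,\qquad\ell\ge0.
\end{equation}
By monotonicity in $\ell$, the convergence is uniform for bounded $\ell$.

\begin{lemma}\label{l.F}
For each $\omega>0$ there is $D>0$ with the following property. For all $\delta,\eps>0$ and every interval $I$ with $|I|\le\delta$,
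\[
\P\big(\|V_I\|^2\le D\delta,\ \|V_I\|_*\le\eps\big)\ge e^{-\omega\delta N}\qquad\text{for all large }N.
\]
\end{lemma}

\begin{proof}
Choose $s$ with $\chi s^p=\omega/2$, and let $D=\omega/s$. By Proposition \ref{p.clock} and \eqref{e.weak},
\begin{align*}
\P(\|V_I\|^2\le D\delta)&\ge\E e^{-sN\|V_I\|^2}-e^{-\omega\delta N}\ge e^{-\omega\delta N/2-o(N)},\\
\P(\|V_I\|_*\le\eps)&\ge\E e^{-N\|V_I\|_*^2}-e^{-\eps^2N}\ge e^{-o(N)}.
\end{align*}
Combine these by Theorem \ref{t.cor}(ii).
\end{proof}

\subsection{Small deviations for $Z$}

For an $R$-periodic function $f$, let $\cE_R(f)=\frac12\int_0^R\Gamma(f)\,dx$, and put
\[
\kappa_R:=\inf\Big\{\cE_R(f)+b\int_0^R|f|^{2p}dx:\ \int_0^Rf^2dx=1\Big\}.
\]

\begin{lemma}\label{l.var}
We have $0<\kappa<\infty$ and $\liminf_{R\to\infty}\kappa_R\ge\kappa$. The infimum in \eqref{e.kappa} may be restricted to non-negative $f\in C_c^\infty$.
\end{lemma}

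\begin{proof}
Finiteness is clear. If $\|f\|_2=1$, then $1\le\|f\|_\infty^{2-2p}\int|f|^{2p}$, while $\|f\|_\infty^2\le c(1+\cE(f))$ by \eqref{e.sup}. Hence $\kappa>0$.

For the last assertion, first replace $f$ by $|f|$, which does not increase $\cE$. Then multiply by a wide smooth cutoff, mollify, and normalize. These approximations converge in the Sobolev space $H^{\alpha/2}$. The integral of $|f|^{2p}$ converges as well, by dominated convergence.

For the periodic problem, take $\phi_0\in C_c^\infty((0,1))$ with $0\le\phi_0\le1$, and let $\phi=\phi_0(\cdot/R)$. Given an admissible periodic $f$, put $g_a=\phi f(\cdot+a)$. Then
\[
\int_0^R\|g_a\|_2^2\,da=\|\phi\|_2^2,\qquad\int_0^R\cE(g_a)\,da\le\cE(\phi)+R\,\cE_R(f).
\]
For $\alpha=2$, the inequality follows from $\int_0^Rff'=0$. For $\alpha<2$, it follows by integrating the identity
\begin{multline*}
\int_0^R(g_a(x+z)-g_a(x))^2da\\
=(\phi(x+z)-\phi(x))^2+\phi(x+z)\phi(x)\int_0^R(f(a+z)-f(a))^2da
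\end{multline*}
against $\frac12dx\,\nu(dz)$. Since $\|g_a\|_2\le1$ and $p<1$,
\[
\kappa\|g_a\|_2^2\le\cE(g_a)+b\int|g_a|^{2p}\le\cE(g_a)+b\int_0^R|f|^{2p}.
\]
Averaging over $a$ gives $\kappa\|\phi_0\|_2^2\le R^{-\alpha}\cE(\phi_0)+\kappa_R$. Let $R\to\infty$, and then let $\|\phi_0\|_2\to1$.
\end{proof}

\begin{prop}\label{p.U}
We have $\limsup_{N\to\infty}N^{-1}\log\Pi_N\le-\kappa$.
\end{prop}

\begin{proof}
Fix $\eta\in(0,1)$ and $R>0$. Take $D$ from Lemma \ref{l.F} with $\omega=\eta/R$. Then choose $\delta=R/m$, with $m$ a large integer, and $\eps$ so that Proposition \ref{p.up} applies. In Notation \ref{n.V}, let
\[
F_j=\{\|V_{J_j}\|^2\le D\delta,\ \|V_{J_j}\|_*\le\eps\}.
\]
Let $\tilde V_j$, $j\in\mathbb Z$, be independent of each other and of $X$, with $\tilde V_j$ distributed as $V_{J_j}$ given $F_j$. Then $\tilde V=\sum_j\tilde V_j$ belongs to $\cV(\delta,\eps)$.

Condition on $X$. Its range up to time $N$ is bounded, so only finitely many blocks matter. By Theorem \ref{t.cor}(i), the conditional probability of $\{Z_N^*\le r_N\}$ does not decrease if we delete the scenery outside $\bigcup_jJ_j$. By Theorem \ref{t.cor}(ii), it does not decrease if we then condition on the relevant events $F_j$. Using \eqref{e.ident} and Proposition \ref{p.up}, we get
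\[
\Pi_N\le\P\Big(\sup_{t\le N}|A_t^{\tilde V}|\le1\Big)
\le ce^{\eta N}\E e^{-\theta\int_0^Nq_{\tilde V}(X_t)dt}
=ce^{\eta N}E_0\prod_{j\in\mathbb Z}\varphi(\ell_j),
\]
where
\[
\ell_j=\frac1{N\delta}\int_0^N1_{I_j}(X_t)\,dt,\qquad\varphi(\ell)=\E e^{-2\theta N\ell\|\tilde V_0\|^2}.
\]

Two decreasing functions of one random variable are positively correlated, so $\varphi(\ell)\varphi(\ell')\le\varphi(\ell+\ell')$. The product is therefore at most $\prod_{j=0}^{m-1}\varphi(\bar\ell_j)$, where $\bar\ell_j=\sum_{i\in\mathbb Z}\ell_{j+im}\le1/\delta$. By Lemma \ref{l.F} and \eqref{e.lap}, uniformly for $\ell\le1/\delta$,
\[
\varphi(\ell)\le\frac{\E e^{-2\theta N\ell\|V_{J_0}\|^2}}{\P(F_0)}
\le\exp\big(N\delta[\omega-(1-\eta)b\ell^p]+o(N)\big).
\]
Let $\nu_N$ be the normalized occupation measure of $X$ modulo $R$ up to time $N$. For a probability measure $\nu'$ on the circle, put $\Psi(\nu')=\delta\sum_{j=0}^{m-1}(\nu'(I_j^\circ)/\delta)^p$. We have shown that
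\[
\Pi_N\le e^{2\eta N+o(N)}E_0\,e^{-N(1-\eta)b\Psi(\nu_N)}.
\]

By the Donsker--Varadhan theorem \cite{DV1,DV2}, $\nu_N$ satisfies the large deviation upper bound in the weak topology. The rate is $\cE_R(f)$ at $f^2dx$ with $f\ge0$, and is infinite at other measures. The function $\Psi$ is bounded and lower semicontinuous, and $\Psi(f^2dx)\ge\int_0^Rf^{2p}$ by concavity. Varadhan's lemma now gives
\[
\limsup_{N\to\infty}N^{-1}\log\Pi_N\le2\eta-(1-\eta)\kappa_R.
\]
Let $\eta\downarrow0$ and $R\to\infty$, and use Lemma \ref{l.var}.
\end{proof}

\begin{prop}\label{p.L}
We have $\liminf_{N\to\infty}N^{-1}\log\Pi_N\ge-\kappa$.
\end{prop}

\begin{proof}
Fix $f$ and $R$ as in Proposition \ref{p.low}, and fix $\eta>0$. Take $D$ from Lemma \ref{l.F} with $\omega=\eta/(2R+6)$. Divide $[-R-3,R+3]$ into intervals $I_1,\dots,I_m$ of equal length $\delta$. Let $\ell_j$ be the supremum of $f^2$ within distance $\delta$ of $I_j$. We take $m$ so large that $\delta\sum_j\ell_j^p\le\int f^{2p}+\eta$. Put
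\[
V_j=V_{I_j},\qquad V=\sum_jV_j,\qquad F_j=\{\|V_j\|^2\le D\delta,\ \|V_j\|_*\le\eps/m\}.
\]
On $\bigcap_jF_j$ we have $\|V\|\le K:=m\sqrt{D\delta}$ and $\|V\|_*\le\eps$. Choose $\eps$ so that Proposition \ref{p.low} applies. By Lemma \ref{l.loc} and \eqref{e.mass}, we may decrease $\eps$ so that, on $F_j$,
\[
\theta\int f^2d\mu_{V_j}\le2\theta\ell_j\|V_j\|^2+\eta/m.
\]

Conditioning on $(X,B')$ and using Theorem \ref{t.cor}(i) gives
\[
\Pi_N\ge\P\Big(\sup_{t\le N}|Z_t/r_N+\eta B'_t|\le1\Big).
\]
As long as $X$ stays in $(-R-2,R+2)$, we have $Z/r_N=A^V$. Apply Proposition \ref{p.low}, then \eqref{e.sign}, and then Theorem \ref{t.cor}(ii):
\begin{align*}
\Pi_N&\ge ce^{-N(\cE(f)+\theta\eta^2+\eta)}\,\E\Big[e^{-\theta N\int f^2d\mu_V};\ \bigcap_jF_j\Big]\\
&\ge ce^{-N(\cE(f)+\theta\eta^2+2\eta)}\prod_j\E\big[e^{-2\theta N\ell_j\|V_j\|^2};\ F_j\big]\\
&\ge ce^{-N(\cE(f)+\theta\eta^2+2\eta)}\prod_j\P(F_j)\,\E e^{-2\theta N\ell_j\|V_j\|^2}.
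\end{align*}
By Lemma \ref{l.F} and \eqref{e.lap},
\[
\liminf_{N\to\infty}N^{-1}\log\Pi_N\ge-\cE(f)-b\int f^{2p}-\theta\eta^2-(3+b)\eta.
\]
Let $\eta\downarrow0$ and optimize over $f$ using Lemma \ref{l.var}.
\end{proof}

Theorem \ref{t.main} follows from \eqref{e.Pi}, Lemma \ref{l.var}, and Propositions \ref{p.clock}, \ref{p.U} and \ref{p.L}.

\subsection{Explicit constants and Chung's law}

\begin{proof}[Proof of Theorem \ref{t.gauss}]
Let $\beta=2$. By Widom's theorem \cite{Wi}, the covariance operator of $\Phi$ on $L^2[0,1]$ has eigenvalues $\lambda_n\sim(\pi n)^{-\alpha}$. Hence, as $\lambda\to\infty$,
\begin{align*}
-\log\E e^{-2\lambda\int_0^1\Phi^2}&=\frac12\sum_n\log(1+4\lambda\lambda_n)\\
&\sim\frac{(4\lambda)^{1/\alpha}}{2\pi}\int_0^\infty\log(1+k^{-\alpha})\,dk
=\frac{(4\lambda)^{1/\alpha}}{2\sin(\pi/\alpha)}.
\end{align*}
This gives the stated value of $b$.

If also $\alpha=2$, then $\kappa=\inf\{\|f'\|_2^2+\frac\pi2\|f\|_1:\|f\|_2=1\}$. Minimizing over the dilations $s^{1/2}f(s\,\cdot)$ gives
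\[
\kappa=5\Big(\frac\pi8\Big)^{4/5}\inf_{\|f\|_2=1}\big(\|f'\|_2^2\|f\|_1^4\big)^{1/5}.
\]
The sharp Nash inequality on the line \cite{CL} states that $\|f'\|_2^2\|f\|_1^4\ge\frac{16\pi^2}{27}\|f\|_2^6$, with equality for $f=(1+\cos x)1_{[-\pi,\pi]}$. Thus $\kappa=2^{1/5}\cdot5(\pi^2/24)^{3/5}$. In this case $X$ and $W$ are $\sqrt2$ times standard Brownian motions, so $Z\overset d=2^{1/4}\Delta$. The constant for $\Delta$ is therefore $2^{-1/5}\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.LIL}]
Let $\psi(t)=t^H(\log\log t)^{-1/\gamma}$. By Theorem \ref{t.main} and scaling, for $a>0$,
\begin{equation}\label{e.BC}
\P(Z_t^*\le a\psi(t))=(\log t)^{-\kappa a^{-\gamma}+o(1)}.
\end{equation}
If $a<\kappa^{1/\gamma}$, this is summable along $t=s^n$ for every $s>1$. The Borel--Cantelli lemma and monotonicity give $\liminf Z_t^*/\psi(t)\ge as^{-H}$. Letting $s\downarrow1$ and $a\uparrow\kappa^{1/\gamma}$ proves the lower bound.

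Now let $a>\kappa^{1/\gamma}$, and choose $s>1$ with $s\kappa a^{-\gamma}<1$. Put
\[
t_n=\exp(n^s),\qquad I_n=[-n^2t_n^{1/\alpha},n^2t_n^{1/\alpha}].
\]
Let $\mathcal F_n$ be generated by $X$ up to time $t_n$ and the scenery on $I_n$. The event
\[
\Omega_n=\Big\{\sup_{t_{n-1}\le t\le t_n}\Big|\int_{I_n\setminus I_{n-1}}(L_t-L_{t_{n-1}})\,dW\Big|\le a\psi(t_n)\Big\}
\]
belongs to $\mathcal F_n$. The scenery that it uses is independent of $\mathcal F_{n-1}$. By the Markov property, translation invariance, and Theorem \ref{t.cor}(i),
\[
\P(\Omega_n\mid\mathcal F_{n-1})\ge\P(Z_{t_n}^*\le a\psi(t_n)).
\]
The right side is not summable, by \eqref{e.BC}. By L\'evy's conditional Borel--Cantelli lemma, $\Omega_n$ occurs infinitely often a.s.

Since $\E\sup_{t\le1}|X_t|<\infty$, almost surely $X$ stays in $I_n$ up to time $t_n$ for all large $n$. For all large $n$ we therefore have, on $\Omega_n$,
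\[
Z_{t_n}^*\le a\psi(t_n)+Y_n,\qquad Y_n:=\sup_{t\le t_n}\Big|\int_{I_{n-1}}L_t\,dW\Big|.
\]
Let $I_n'=t_n^{-1/\alpha}I_{n-1}$. By scaling, \eqref{e.L2} and \eqref{e.dual},
\[
\P(Y_n>t_n^H/n)\le c\,\E\big[1\wedge n^2\|\xi_{I_n'}\|^2\big]
\le c\big(1-\E e^{-n^2\|\xi_{I_n'}\|^2}\big)\le cn^\beta|I_n'|.
\]
The lengths $|I_n'|$ decay faster than any power of $n$. So a.s., eventually, $Y_n\le t_n^H/n=o(\psi(t_n))$. Hence $\liminf Z_t^*/\psi(t)\le a$, which completes the proof for $Z$.

For the random walk we use the strong approximation of Zhang \cite{Zh}, which extends \cite{KL,CKS}; see also \cite[equation (5)]{GHS}. Under our moment assumption, it provides a coupling and $\delta>0$ such that
\[
\max_{m\le n}|K_m-\Delta_m|=o(n^{3/4-\delta})\qquad\text{a.s.}
\]
The variables $\sup_{m\le t\le m+1}|\Delta_t-\Delta_m|$ are identically distributed. They are square integrable by Kolmogorov's criterion, since $\E|\Delta_t-\Delta_s|^2=c|t-s|^{3/2}$. Their maximum over $m\le n$ is thus $o(n^{1/2})$ a.s. So $\max_{m\le n}|K_m|$ obeys the same liminf law as $\sup_{t\le n}|\Delta_t|$. By the first part and Theorem \ref{t.gauss}, the constant is $(5(\pi^2/24)^{3/5})^{5/4}$.
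\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} A.~N. Borodin. A limit theorem for sums of independent random variables defined on a recurrent random walk. {\em Dokl. Akad. Nauk SSSR}, 246:786--787, 1979.

\bibitem{CL} E.~A. Carlen and M.~Loss. Sharp constant in Nash's inequality. {\em Internat. Math. Res. Notices}, (7):213--215, 1993.

\bibitem{CGPS1} F.~Castell, N.~Guillotin-Plantard, F.~P\`ene, and B.~Schapira. On the one-sided exit problem for stable processes in random scenery. {\em Electron. Commun. Probab.}, 18, no.~33, 2013.

\bibitem{CGPS2} F.~Castell, N.~Guillotin-Plantard, F.~P\`ene, and B.~Schapira. On the local time of random processes in random scenery. {\em Ann. Probab.}, 42:2417--2453, 2014.

\bibitem{CKS} E.~Cs\'aki, W.~K\"onig, and Z.~Shi. An embedding for the Kesten--Spitzer random walk in random scenery. {\em Stochastic Process. Appl.}, 82:283--292, 1999.

\bibitem{DM} D.~Dobbs and T.~Melcher. Small deviations for time-changed Brownian motions and applications to second-order chaos. arXiv:1309.0705, 2013.

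\bibitem{DV1} M.~D. Donsker and S.~R.~S. Varadhan. Asymptotic evaluation of certain Markov process expectations for large time, I. {\em Comm. Pure Appl. Math.}, 28:1--47, 1975.

\bibitem{DV2} M.~D. Donsker and S.~R.~S. Varadhan. Asymptotics for the Wiener sausage. {\em Comm. Pure Appl. Math.}, 28:525--565, 1975.

\bibitem{ENT} A.~Eskenazis, P.~Nayar, and T.~Tkocz. Gaussian mixtures: entropy and geometric inequalities. {\em Ann. Probab.}, 46:2908--2945, 2018.

\bibitem{FOT} M.~Fukushima, Y.~Oshima, and M.~Takeda. {\em Dirichlet forms and symmetric Markov processes}. De Gruyter, second edition, 2011.

\bibitem{GKS} N.~Gantert, W.~K\"onig, and Z.~Shi. Annealed deviations of random walk in random scenery. {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 43:47--76, 2007.

\bibitem{GHS} N.~Guillotin-Plantard, Y.~Hu, and B.~Schapira. The quenched limiting distributions of a one-dimensional random walk in random scenery. {\em Electron. Commun. Probab.}, 18, no.~85, 2013.

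\bibitem{JS} J.~Jacod and A.~N. Shiryaev. {\em Limit theorems for stochastic processes}. Springer, second edition, 2003.

\bibitem{KS} H.~Kesten and F.~Spitzer. A limit theorem related to a new class of self-similar processes. {\em Z. Wahrsch. Verw. Gebiete}, 50:5--25, 1979.

\bibitem{KL} D.~Khoshnevisan and T.~M. Lewis. A law of the iterated logarithm for stable processes in random scenery. {\em Stochastic Process. Appl.}, 74:89--121, 1998.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. {\em Comm. Math. Phys.}, 104:1--19, 1986.

\bibitem{KuL} J.~Kuelbs and W.~V. Li. A functional LIL for stochastic integrals and the L\'evy area process. {\em J. Theoret. Probab.}, 18:261--289, 2005.

\bibitem{Li} W.~V. Li. A Gaussian correlation inequality and its applications to small ball probabilities. {\em Electron. Commun. Probab.}, 4:111--118, 1999.

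\bibitem{LS} W.~V. Li and Q.-M. Shao. Gaussian processes: inequalities, small ball probabilities and applications. In {\em Handbook of Statistics}, volume~19, pages 533--598, 2001.

\bibitem{Pe} F.~P\`ene. Limit theorems for additive functionals of random walks in random scenery. arXiv:2101.00890, 2021.

\bibitem{RY} D.~Revuz and M.~Yor. {\em Continuous martingales and Brownian motion}. Springer, third edition, 1999.

\bibitem{Ro} T.~Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. {\em Far East J. Theor. Stat.}, 48:139--145, 2014.

\bibitem{Wi} H.~Widom. Asymptotic behavior of the eigenvalues of certain integral equations. {\em Trans. Amer. Math. Soc.}, 109:278--295, 1963.

\bibitem{Zh} L.-X. Zhang. The strong approximation for the Kesten--Spitzer random walk. {\em Statist. Probab. Lett.}, 53:21--26, 2001.

\end{thebibliography}

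\end{document}
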